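\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cost}{cost}

\title{Reed's conjecture for graphs without large cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for some absolute constant $c>0$, every graph of maximum degree $\Delta$ and clique number $\omega\le c\Delta$ has chromatic number at most $\lceil(\Delta+1+\omega)/2\rceil$. This is the exact bound conjectured by Reed in 1998. For large $\Delta$ it was known when $\omega$ is at most about $\Delta^{1/100}$ or at least $(1-10^{-8})\Delta$. We also show that $(1/2-c)\Delta$ colours suffice when $\omega\le c\sqrt{\Delta\log\Delta}$, a threshold that is best possible up to the constant.

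The main tool is a local random procedure that finds evenly distributed independent sets of density greater than $2/\Delta$ in graphs with small clique number and no almost complete subgraph on about $\Delta$ vertices.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a finite graph $G$, write $\chi$ for its chromatic number, $\Delta$ for its maximum degree and $\omega$ for the order of its largest clique. Then $\omega\le\chi\le\Delta+1$. Both bounds can be read off from the neighbourhoods of single vertices, and a basic problem in graph colouring is to decide how far the absence of large cliques pushes $\chi$ below the greedy bound. The best-known prediction is the following.

\begin{conjecture}[Reed~\cite{Ree98}]\label{conj:reed}
Every graph satisfies $\chi\le\lceil(\Delta+1+\omega)/2\rceil$.
\end{conjecture}

\noindent
The corresponding bound on the independence number is due to Fajtlowicz~\cite{Faj78}, and the fractional relaxation is true~\cite[Ch.~21]{MoRe02}. The conjecture also holds for claw-free graphs~\cite{Kin09} and for graphs whose maximum degree is very close to their order~\cite{Rab08}. For general graphs of large maximum degree, Hurley, de Joannis de Verclos and Kang~\cite{HJK22} obtained $\chi\le\lceil0.881(\Delta+1)+0.119\omega\rceil$. Reed himself settled the top of the range of $\omega$.

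\begin{theorem}[Reed~\cite{Ree98}]\label{thm:reed}
Conjecture~\ref{conj:reed} holds if $\Delta$ is large and $\omega\ge(1-10^{-8})\Delta$.
\end{theorem}

The bottom of the range belongs to the theory of locally sparse graphs. Johansson~\cite{Joh96} proved that $\chi=O(\Delta/\log\Delta)$ for triangle-free graphs, Molloy~\cite{Mol19} reduced the constant to $1+o(1)$, and a recent preprint~\cite{OAI26} obtains the same order for every fixed $\omega$. Davies, Kang, Pirot and Sereni~\cite{DKPSalg,DKPSmain} derived many bounds of this kind from one local inequality for the hard-core model, which they call local occupancy. Their work is our starting point. Among its consequences is the following (see also~\cite[Sec.~1.2]{HJK22}).

\begin{theorem}[Davies, Kang, Pirot and Sereni~\cite{DKPSmain}]\label{thm:dkps}
Fix $b<1/100$. Conjecture~\ref{conj:reed} holds if $\Delta$ is large and $\omega\le\Delta^{b}$.
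\end{theorem}

\subsection{Our contributions}

We extend Theorem~\ref{thm:dkps} to clique numbers that are linear in $\Delta$.

\begin{theorem}\label{thm:main}
There exists $c>0$ such that every graph with $\omega\le c\Delta$ satisfies
\[\chi\le\left\lceil\frac{\Delta+1+\omega}{2}\right\rceil.\]
\end{theorem}

\noindent
There is no error term and no restriction on the number of vertices. The proof also shows what a graph in this range must contain if it is to need about $\Delta/2$ colours.

\begin{theorem}\label{thm:stab}
There exists $c>0$ such that the following holds. If $\omega\le c\Delta$ and every set of at least $0.9\Delta$ vertices contains three independent vertices, then $\chi\le(1/2-c)\Delta$. In particular, $\chi\le(1/2-c)\Delta$ whenever $\omega\le c\sqrt{\Delta\log\Delta}$.
\end{theorem}

\noindent
The last assertion follows from the preceding one and the bound $R(3,k)=O(k^2/\log k)$ of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS80}.

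Like~\cite{DKPSalg}, we reduce colouring to a local statement about random independent sets, but we do not use the hard-core model. We put weights on the vertices and grow an independent set by \emph{moves}, each of which selects at most two vertices and reweights their surroundings. The central fact is that some move increases a certain quadratic potential, unless the graph contains an almost complete subgraph on about $\Delta$ vertices. Linear programming duality turns this into a gain at every vertex at once. We can therefore colour everything outside the almost complete subgraphs with fewer than $\Delta/2$ colours. These subgraphs are then coloured by matching theory, and much of the remaining work goes into ensuring that not a single colour is wasted at this stage.

Several ingredients have precedents. Reweighted random colouring goes back to Johansson~\cite{Joh96}, and our potential is a vertex-by-vertex form of the quadratic programme of Motzkin and Straus~\cite{MoSt65}. Taking two vertices from one cluster, and the role that density $1/2$ then plays, are ideas from Ramsey--Tur\'an theory~\cite{Sze72,BoEr76}. The division into sparse and dense parts follows Reed~\cite{Ree98,MoRe02}.

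\subsection{Optimality}\label{sub:opt}

Kim~\cite{Kim95} constructed triangle-free graphs on $n$ vertices with independence number $O(\sqrt{n\log n})$. Their complements have $\omega=O(\sqrt{\Delta\log\Delta})$ and $\chi\ge n/2>\Delta/2$. Hence the threshold in Theorem~\ref{thm:stab} has the right order. Joining such a complement to a clique of any order gives
\[\chi\ge(\Delta+1+\omega)/2-O(\sqrt{\Delta\log\Delta}).\]
Thus, unlike in the range of Theorem~\ref{thm:dkps}, the conjectured bound is nearly attained in most of the range of Theorem~\ref{thm:main}. Neither the coefficient of $\Delta$ nor that of $\omega$ can be lowered.

\subsection{Organisation}

Section~\ref{sec:framework} sets up the framework and derives its main theorem from a lemma about moves. Section~\ref{sec:app} proves Theorems~\ref{thm:main} and~\ref{thm:stab}. The lemma about moves is proved in Appendix~\ref{app:framework}, and four lemmas used in Section~\ref{sec:app} are proved in Appendix~\ref{app:app}. We use the Chernoff bound and the symmetric Lov\'asz local lemma as in~\cite{MoRe02}.

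\section{The framework}\label{sec:framework}

\begin{definition}
A vertex set $F$ is \emph{$(\sigma,\Delta)$-dense} if $|F|\ge(1-\sigma)\Delta$ and $F$ spans at least $(1-\sigma)|F|^2/2$ edges.
\end{definition}

In the next theorem $\Delta$ is a real parameter, not necessarily the maximum degree.

\begin{theorem}\label{thm:frame}
For every $\sigma\in(0,1/2)$ there are $\delta,c>0$ such that the following holds. Let $H$ be a graph with maximum degree at most $2\Delta$ and clique number at most $c\Delta$. Let $A\subset V(H)$ be such that $H-A$ has no $(\sigma,\Delta)$-dense set. Let $\cT$ be a family of vertex sets of size at most $\Delta^2$, with each vertex in at most $\Delta^2$ of them. Then $H$ has an independent set $I$ such that, for every $T\in\cT$,
\[|I\cap T|\ge\frac2\Delta\sum_{v\in T}\left(2-\frac{\deg(v)}{\Delta}+\delta-\sigma\one_A(v)\right)-\Delta^{3/4}.\]
\end{theorem}

\noindent
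For a $\Delta$-regular graph, this gives density close to $2/\Delta$ when $A=V(H)$, and density greater than $2/\Delta$ when $A$ is empty.

\subsection{Moves}

Let $w\ge0$ be a weighting of the vertices. Write $\mu(X)=\sum_{v\in X}w_v$, and define the \emph{potential} of $v$ by
\[\phi_w(v)=w_v\bigl(2-\mu(N(v))\bigr).\]
The \emph{density} of a set $F$ is $\mu(F)^{-2}\sum w_uw_v$, the sum being over ordered pairs of adjacent vertices of $F$. We call $F$ \emph{$\sigma$-dense} if its weight and its density are both at least $1-\sigma$.

\begin{definition}
A \emph{$k$-move} is a pair $M=(J,h)$. Here $J$ is an independent set of at most two vertices, and $h$ is a function from the vertices to $[-k,1]$ that equals $1$ on the closed neighbourhood $N[J]$. The support of $h$ must have weight at most $k$ and lie in a ball of radius $k$. Given rewards $\kappa(v)$, the \emph{gain} of $M$ at $v$ is
\[g_M(v)=\kappa(v)\one_J(v)+\phi_{(1-h)w}(v)-\phi_w(v).\]
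\end{definition}

\begin{lemma}\label{lem:rates}
For every $\sigma\in(0,1/2)$ there exists $k\ge1$ such that the following holds. Consider a graph with positive weights in which every neighbourhood has weight at most $2$ and every clique has weight at most $1/k$. Let $A$ be a vertex set meeting every $\sigma$-dense set, and let $\kappa=1/2+\sigma\one_A$. Then there are finitely many $k$-moves $M=(J_M,h_M)$ and rates $x_M\ge0$ such that, for every vertex $v$,
\[\sum_{M:\,v\in J_M}x_M\le w_v,\qquad\sum_{M:\,h_M(v)\ne0}x_M\le4,\qquad\sum_Mx_Mg_M(v)\ge\frac{w_v}{k}.\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:frame}}

We maintain an independent set $I$ and weights $w\ge0$ that vanish on $N[I]$. Initially $I=\varnothing$ and $w=1/\Delta$. There will be a bounded number of rounds, each multiplying weights by a bounded factor, so $w=O(1/\Delta)$ throughout. We choose $c$ last. Then $\Delta\ge1/c$ is large, and cliques are always light enough for Lemma~\ref{lem:rates}.

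Let $\xi>0$ be a small constant, fixed below. After each round we \emph{clean}: we set $w_v=0$ whenever $w_v<\xi/\Delta$ or $\mu(N(v))>2$. Cleaning can lower $\phi_w(v)$ only when it sets a weight $w_v<\xi/\Delta$ to zero. Over the whole procedure it therefore costs each vertex at most $2\xi/\Delta$.

\subsubsection{One round}

Apply Lemma~\ref{lem:rates} to the subgraph induced by the vertices of positive weight. Order the moves arbitrarily, and activate each $M$ independently with probability $\tau x_M$, where $\tau$ is small in terms of $k$. A vertex $v$ in the support of exactly one active move $M$ gets the new weight $w'_v=(1-h_M(v))w_v$. A vertex in the supports of two or more gets weight $0$, and other weights are unchanged. For each active $M$, add to $I$ those vertices of $J_M$ that lie in the support of no earlier active move. The resulting set $I'$ is independent, and $w'$ vanishes on $N[I']$.

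The moves whose supports meet a given pair of vertices have total rate at most $8$. Expanding $\EE w'_v$, $\EE w'_uw'_v$ and $\Pr(v\in I'\setminus I)$ to first order in $\tau$, and using $\mu(N(v))\le2$ when $w_v>0$, we obtain
\begin{equation}\label{eq:round}
\EE\bigl[\kappa(v)\one_{I'\setminus I}(v)+\phi_{w'}(v)\bigr]-\phi_w(v)=\tau\sum_Mx_Mg_M(v)+O_k(\tau^2)w_v\ge\frac{\tau w_v}{2k}.
\end{equation}

\subsubsection{Concentration}

For $T\in\cT$ put
\[\Psi(T)=(1/2+\xi)|I\cap T|+\sum_{v\in T}\phi_w(v).\]
Expose the moves in order. Switching the status of a move $M$ with support $X$ changes the conditional expectation of the new value of $\Psi(T)$ by at most
\[c_M=O\bigl(|J_M\cap T|+|X\cap T|/\Delta+e(X,T)/\Delta^2\bigr).\]
Indeed, only weights in $X$ change, vertices selected by earlier moves are unaffected, and later moves select at most $\mu(X\cap T)$ vertices of $X\cap T$ in expectation. Positive weights are at least $\xi/\Delta$, so $|X|=O(\Delta)$ and $c_M=O(1)$. The bounds on the rates give $\sum_Mx_Mc_M=O(|T|/\Delta)=O(\Delta)$.

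The exposure martingale thus has increments $O(1)$ and total conditional variance $O(\Delta)$. By Freedman's inequality~\cite{Fre75}, the new $\Psi(T)$ is within $\Delta^{2/3}$ of its mean, except with probability $\exp(-\Omega(\Delta^{1/3}))$. The events for $T$ and $T'$ involve a common move only if these sets are within distance $2k+2$. By the local lemma there is an outcome that is good for every $T$. We fix it and continue.

\subsubsection{Finishing the proof}

In the first round use the given $\sigma$ and $A$, and define $\delta=\tau/(4k)$ with the constants of this round. Since $\Pr(v\in I')\le1/\Delta$, inequality~\eqref{eq:round} shows that afterwards
\[\Psi(T)\ge\Psi_0(T)-\Delta^{2/3},\qquad\text{where }\Psi_0(T)=\frac1\Delta\sum_{v\in T}\left(2-\frac{\deg(v)}\Delta+2\delta-\sigma\one_A(v)\right).\]
Put $\xi=\delta/10$. Run a large constant number of further rounds, applying Lemma~\ref{lem:rates} with $\xi$ in place of $\sigma$ and with every vertex in $A$. In each of them $\Psi(T)$ increases by at least a fixed positive multiple of $\mu(T)$, less $\Delta^{2/3}$ and the cost of cleaning.

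Finally, run one round with the moves $(\{v\},\one_{N[v]})$, activated with probabilities $w_v/4$. It selects each $v$ with probability at least $w_v/8$. By the same concentration argument, we may assume that it adds at least $\mu(T)/8-\Delta^{2/3}$ vertices of every $T$ to $I$.

Fix $T$. We suppress errors of order $\Delta^{2/3}$. If $\mu(T)\le\xi|T|/\Delta$ after some cleaning, then at that time
\[(1/2+\xi)|I\cap T|\ge\Psi(T)-2\mu(T)\ge\Psi_0(T)-4\xi|T|/\Delta.\]
Hence either $|I\cap T|\ge6|T|/\Delta$ or $|I\cap T|/2\ge\Psi_0(T)-10\xi|T|/\Delta$, and both alternatives give the required bound.

Otherwise $\Psi(T)$ grows by a fixed multiple of $|T|/\Delta$ in each of the further rounds. Given enough of them, it exceeds $100|T|/\Delta$ before the final round. As $\Psi(T)\le|I\cap T|+2\mu(T)$, the final round then yields $|I\cap T|\ge\Psi(T)/16\ge6|T|/\Delta$. \qed

\section{Application to Reed's conjecture}\label{sec:app}

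We prove Theorems~\ref{thm:main} and~\ref{thm:stab} together. Choose constants
\[1\gg\eps\gg\rho\gg1/g\gg\sigma\gg\gamma\gg\xi\gg\gamma'\gg c,\]
each small enough in terms of those before it, with $g$ an integer. Let $\delta\le1$ be given by Theorem~\ref{thm:frame} for the parameter $\sigma/10$, and put $\eta=\sigma^{1/4}$. Here and in Appendix~\ref{app:app}, $o(1)$ denotes a quantity that tends to $0$ with $\sigma$ while $\eps,\rho,g$ stay fixed.

Let $G$ satisfy $\omega\le c\Delta$. We seek a $q$-colouring, where $q=\lceil(\Delta+1+\omega)/2\rceil$ for Theorem~\ref{thm:main} and $q=\lceil(1/2-\gamma\delta/6)\Delta\rceil$ for Theorem~\ref{thm:stab}. We shall twice use the following result.

\begin{theorem}[Haxell~\cite{Hax01}]\label{thm:haxell}
If the vertices of a graph of maximum degree $d$ are partitioned into nonempty parts of size at least $2d$, then some independent set meets every part.
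\end{theorem}

\subsection{Pieces}

For as long as possible, choose a $(\sigma,\Delta)$-dense set $F_i$ disjoint from $K_1,\dots,K_{i-1}$, and let $K_i$ be the set of vertices with at least $(1-\eps)\Delta$ neighbours in $F_i$. Call the sets $K_i$ \emph{pieces}. The set $S$ of remaining vertices contains no $(\sigma,\Delta)$-dense set.

We have $|F_i|\le\Delta/(1-\sigma)$ and $\sum_{v\in F_i}(\Delta-|N(v)\cap F_i|)\le3\sigma\Delta^2$. Therefore $|K_i\mathbin{\triangle}F_i|\le4\sigma\Delta/\eps$. In particular the sets $F_i$ are almost disjoint, so the pieces are disjoint. It also follows that every piece $K$ has these properties.
\begin{itemize}
\item Its size is within $\eta^2\Delta$ of $\Delta$, and at most $\eta^2\Delta^2$ edges leave it.
\item A vertex of $K$ has at most $2\eps\Delta$ neighbours outside $K$ and at most $2\eps\Delta$ non-neighbours in $K$.
\item A vertex outside $K$ has at least $\eps\Delta/2$ non-neighbours in $K$.
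\end{itemize}

In each piece $K$ fix a maximal family of disjoint independent triples, and let $t_K$ be its size. Call $K$ \emph{loose} if $t_K\ge\eta\Delta$, and \emph{tight} otherwise. Let $K^0$ be what remains of $K$ when the triples are removed, so that $K^0$ has no independent triple. Under the hypothesis of Theorem~\ref{thm:stab}, every piece is loose.

Most of each piece will be coloured at the very end, using the next two lemmas.

\begin{lemma}\label{lem:matching}
Let $H$ be a graph with no independent triple and with clique number at most $\omega$. Then $\chi(H)\le\lceil(\deg_H(v)+1+\omega)/2\rceil$ for all but at most $\omega$ vertices $v$.
\end{lemma}

\begin{lemma}\label{lem:complete}
Consider a proper partial colouring of $G$ in which all of $S$ is coloured. Suppose that the uncoloured vertices of each piece $K$ are partitioned into at least $\Delta/4$ independent sets of size at most $3$, called cells. Suppose also that $K$ has at least as many usable colours as cells, where a colour is \emph{usable} if it does not appear in $K$ and at most $\Delta/100$ vertices of $K$ have a neighbour of that colour. Then the colouring extends to $G$.
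\end{lemma}

The difficulty is that a colour class of $S$ may dominate a tight piece. Such a class need only account for one neighbour of each vertex of the piece, whereas we can afford to lose a colour only in exchange for two. We shall colour $S$ so that almost every such colour can still be given to a vertex of the piece.

\subsection{Special vertices}

Let $K$ be tight. Let $K^*$ consist of the vertices of $K^0$ with at most $\eta\Delta$ neighbours outside $K$, so that $|K\setminus K^*|=o(\Delta)$.

Let $X_K$ consist of the $\lceil\eps^2\Delta\rceil$ vertices of $K^*$ with the most neighbours in $S$, and let $e_K$ be the least such number of neighbours in $X_K$. Define $Y_K$ and $f_K$ in the same way, counting neighbours in other pieces instead. At each vertex of $Y_K$, \emph{designate} for $K$ exactly $f_K$ edges that go to other pieces. For $v\in K^0$, let $n(v)$ be the number of its non-neighbours in the triples of $K$.

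\begin{lemma}\label{lem:special}
There are sets $R_K\subset K^*$ of \emph{special} vertices, one for each tight piece $K$, with the following properties.
\begin{enumerate}[label=\upshape(R\arabic*)]
\item\label{R1} $|R_K\cap X|=\rho|K\cap X|+o(\Delta)$ whenever $X$ is $K$, $X_K$, $Y_K$, or $N(u)$ for some $u\notin K$.
\item\label{R2} $\sum_{v\in R_K}n(v)\le7\eps\rho t_K\Delta$.
\item\label{R3} At most $2\rho f_K\Delta$ edges join $K^*\setminus Y_K$ to special vertices of other pieces.
\item\label{R4} At least $\rho\eps^2f_K\Delta/4$ edges designated for $K$ join $R_K$ to vertices that are not special.
\end{enumerate}
\end{lemma}

Let $B_K$ be the set of vertices of $S$ with at least $0.4\Delta$ neighbours in the tight piece $K$. Then $|B_K|=o(\Delta)$, and no vertex lies in three of these sets. By Hall's theorem they have disjoint subsets of sizes $\lfloor|B_K|/2\rfloor$. From each subset form as many disjoint groups of size $\lceil1/\xi\rceil$ as possible, and \emph{defer} one uniformly random vertex from each group. The number $n_K$ of vertices deferred by $K$ satisfies
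\begin{equation}\label{eq:defer}
\xi|B_K|/3-1\le n_K\le\xi|B_K|.
\end{equation}
Also declare each special vertex \emph{spare}, independently with probability $\xi$. By the Chernoff bound and the local lemma, we may fix an outcome in which
\begin{itemize}
\item every neighbourhood and every piece contains at most $2\xi\Delta$ deferred vertices and at most $2\xi\Delta$ spare vertices, and
\item every $u\in B_K$ has at least $\xi\eps\rho\Delta/4$ spare non-neighbours in $R_K$.
\end{itemize}
The last number exceeds $2n_K+\omega$. So we can greedily give each vertex $u$ deferred by $K$ a \emph{private pair} of spare vertices of $R_K$ that forms an independent triple with $u$, all these pairs being disjoint.

\subsection{Samples}

For each tight $K$, let $M_K$ be a maximal family of disjoint non-adjacent pairs among the vertices of $R_K\setminus Y_K$ that are not spare. It misses at most $\omega$ of these vertices. By~\ref{R1} we have $|M_K|\ge\rho\Delta/3$.

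Say that a pair in $M_K$ is \emph{free of} $u\in S\setminus B_K$ if it contains no neighbour of $u$. Say that it is free of $u\in B_K$ if it contains a non-neighbour of $u$. In both cases, \ref{R1} shows that at least an $\eps/4$ fraction of $M_K$ is free of $u$.

For each colour $a$ we shall choose a sequence of $g$ pairs from $M_K$, called the \emph{$a$-sample} of $K$. A vertex \emph{touches} a sample if it has a neighbour in it. The colour $a$ is \emph{forbidden} at $u\in S$ if $u$ touches more than $g^2$ of the $a$-samples, or if some $a$-sample has fewer than $200$ terms free of $u$. Let $\cost(u,a)=3$ if $a$ is forbidden at $u$. Otherwise let $\cost(u,a)$ be $2g\eta+\sigma$ times the number of $a$-samples that $u$ touches. Let $\beta_u\Delta$ be the number of neighbours of $u$ outside $S$.

A term of the $a$-sample of $K$ is \emph{void} if it has an edge to the $a$-sample of another piece $K'$ with $f_{K'}\le f_K$. The colour $a$ is \emph{spoilt} for $K$ if at least $100$ terms of its sample are void.

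We also split the colours into palettes. Put
\[\Delta_0=\Delta,\qquad q_0=\lfloor\gamma\Delta\rfloor,\qquad\Delta_1=\Delta-(2+\delta)q_0,\]
and, for $i\ge1$,
\[q_i=\lfloor\gamma'\Delta_i\rfloor,\qquad\Delta_{i+1}=\Delta_i-(2-8\xi)q_i.\]
Stop at the first index $p$ with $\Delta_p\le\xi\Delta$. This $p$ is bounded independently of $\Delta$, and
\[\sum_{i<p}q_i\le q_0+\frac{\Delta_1}{2-8\xi}\le\left(\frac12-\frac{\gamma\delta}3\right)\Delta.\]
We may thus partition the $q$ colours into palettes $\Pi_0,\dots,\Pi_p$, with $|\Pi_i|=q_i$ for $i<p$ and $|\Pi_p|\ge\gamma\delta\Delta/6$.

\begin{lemma}\label{lem:samples}
The samples can be chosen so that the following hold for every tight piece $K$.
\begin{enumerate}[label=\upshape(S\arabic*)]
\item\label{S1} $\sum_{a\in\Pi_i}\cost(u,a)\le(\beta_u+\xi)|\Pi_i|$ for all $u\in S$ and $i\le p$.
\item\label{S2} Each $v\in R_K$ touches the $a$-sample of another piece for at most a tenth of the colours $a\in\Pi_p$.
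\item\label{S3} At most $\rho f_K$ colours are spoilt for $K$.
\item\label{S4} Given $s\le\eta\Delta$ samples of $K$ and $100$ terms from each, these terms include at least $s$ distinct pairs.
\end{enumerate}
\end{lemma}

\subsection{Colouring the sparse part}

For each colour $a$, define a graph $G_a$ on the vertices of $S$ at which $a$ is not forbidden. Two vertices are adjacent in $G_a$ if they are adjacent in $G$, or if both touch the same $a$-sample and their sets of neighbours in it differ.

The added edges increase the clique number by only a constant factor. To see this, choose a random subset of the vertices of each $a$-sample, and keep $u$ if its neighbourhood in every $a$-sample it touches is the chosen subset. Each vertex is kept with probability at least $4^{-g^3}$, and no added edge survives. Hence $\omega(G_a)\le4^{g^3}\omega$.

\begin{lemma}\label{lem:sparse}
There is a proper colouring of $S$ and the private pairs such that the vertices of $S$ of each colour $a$ form an independent set of $G_a$. Each private pair has the colour of its deferred vertex, and private pairs in the same piece have distinct colours.
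\end{lemma}

\begin{proof}
We use $\Pi_0,\dots,\Pi_{p-1}$ in turn on the vertices of $S$ that are not deferred. Let $U_i$ be the set of those still uncoloured when we reach $\Pi_i$. We maintain
\begin{equation}\label{eq:shrink}
|N(v)\cap U_i|\le|N(v)\cap S|\,\Delta_i/\Delta+i\Delta^{3/4}\qquad\text{for all }v\in V(G).
\end{equation}
Let $H$ be the disjoint union of the graphs $G_a[U_i\cap V(G_a)]$ for $a\in\Pi_i$, together with all edges between copies of the same vertex. Its clique number is at most $\max(q_i,4^{g^3}\omega)$. Apply~\eqref{eq:shrink} to $u$ and to the vertices of the samples that $u$ touches. This gives
\[\deg_H(u,a)/\Delta_i\le1-\beta_u+2g\eta\,j+q_i/\Delta_i+\xi,\]
where $j\le g^2$ is the number of $a$-samples touched by $u$. Let $\cT$ consist of the sets $V(H)\cap(N(v)\times\Pi_i)$ for $v\in V(G)$.

For $i=0$, let $A$ be the set of vertices $(u,a)$ such that $u$ touches an $a$-sample. A $(\sigma/10,\Delta)$-dense set of $H-A$ would have all but $\sigma\Delta/5$ of its vertices in a single $G_a$, and these would form a $(\sigma,\Delta)$-dense subset of $S$. So Theorem~\ref{thm:frame} applies with parameter $\sigma/10$. By~\ref{S1}, the copies of any $u\in U_0$ contribute at least $(1+\delta-\gamma-2\xi)q_0$ to the sum in that theorem. We thus colour at least a $(2+\delta)q_0/\Delta$ fraction of each set $N(v)\cap U_0$, up to an error of $\Delta^{3/4}$ vertices.

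For $i\ge1$, apply Theorem~\ref{thm:frame} with parameters $\xi$ and $\Delta_i$ and with $A=V(H)$. Now the copies of $u$ contribute at least $(1-4\xi)q_i$, and the fraction coloured is at least $(2-8\xi)q_i/\Delta_i$. In both cases~\eqref{eq:shrink} holds for $i+1$.

It remains to colour $U_p$ and the deferred vertices from $\Pi_p$. Treat a deferred vertex and its private pair as one object. Allow an object the colours that are not forbidden at its vertex in $S$, except those $a$ for which its private pair touches the $a$-sample of another piece. By~\ref{S1} and~\ref{S2}, at least $|\Pi_p|/3$ colours are allowed.

Two objects conflict in colour $a$ if they are joined in $G$ or in $G_a$, or if they were deferred by the same piece. By~\eqref{eq:shrink} and the choice of the deferred and spare vertices, an object has $O(g^3\xi\Delta)$ conflicts in each allowed colour. Since $g^3\xi$ is much smaller than $\gamma\delta$, Theorem~\ref{thm:haxell} completes the colouring.
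\end{proof}

\subsection{Finishing the proof}

Start from the colouring in Lemma~\ref{lem:sparse}. Call a colour \emph{heavy} for a tight piece $K$ if it is not on a private pair of $K$, and more than $\Delta/200$ vertices of $K$ have a neighbour in $S$ of that colour. At least $\Delta/250$ of these vertices lie in $K^*\setminus X_K$. So the number $j_K$ of heavy colours satisfies
\begin{equation}\label{eq:heavy}
j_K\le500e_K\qquad\text{and}\qquad j_K\le200\eta^2\Delta.
\end{equation}

Let $a$ be heavy and not spoilt for $K$. All vertices of $S$ of colour $a$ that touch the $a$-sample of $K$ have the same neighbours in it, and $a$ is not forbidden at them. Hence at least $100$ terms of this sample are not void and contain a vertex with no neighbour of colour $a$ in $S$. Unless $a$ appears on $B_K$, we may require this of both vertices of the term.

By~\ref{S4} and Hall's theorem, we can assign distinct such pairs to all these colours. Give each colour to those vertices of its pair that have no neighbour of that colour in $S$. Do this in every tight piece. The colouring stays proper, because void terms are avoided and a private pair of colour $a$ touches no $a$-sample of another piece.

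Call a colour \emph{single} in $K$ if it appears on exactly one vertex of $K$. For as long as possible, move a single colour from its vertex to two non-adjacent uncoloured vertices of $R_K$ that have no neighbour of that colour outside $K$. This process terminates. At its end, for every single colour of $K$, all but at most $\omega$ uncoloured vertices of $R_K$ have a neighbour of that colour outside $K$.

We now check the hypothesis of Lemma~\ref{lem:complete}. Only $o(\Delta)$ vertices of each piece are coloured, so there will be at least $\Delta/4$ cells.

\subsubsection{Loose pieces}

Take as cells the triples, a maximal family of disjoint non-adjacent pairs in $K^0$, and the at most $\omega$ remaining vertices. There are at most $(|K|-t_K+\omega)/2\le(1/2-\eta/3)\Delta$ cells. At most $100\eta^2\Delta$ colours are not usable, so enough colours are usable.

\subsubsection{Tight pieces}

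Suppose that $s_1$ colours appear once in $K$, that $s_2$ appear twice, and that $s_0$ further colours are not usable. Then
\[s_1\le|B_K|\qquad\text{and}\qquad s_1+s_2\le j_K+n_K.\]
A colour counted by $s_0$ is either spoilt or not heavy. In the latter case, at least $\Delta/250$ vertices of $K^*\setminus Y_K$ have a neighbour of that colour in another piece, and such a neighbour is special. By~\ref{S3} and~\ref{R3},
\begin{equation}\label{eq:s0}
s_0\le501\rho f_K.
\end{equation}

Let $K'$ be the uncoloured part of $K^0$. Our cells are the triples and the classes of an optimal colouring of $G[K']$, so we need
\[\chi(G[K'])\le q-t_K-s_0-s_1-s_2.\]
Let $W$ be $R_K\cap K'$ with the exceptional vertices of Lemma~\ref{lem:matching} removed. Then $|R_K\setminus W|=o(\Delta)$. It suffices to find $v\in W$ with at most $\Delta-2(t_K+s_0+s_1+s_2)$ neighbours in $K'$.

Let $e(v)$ count the neighbours of $v$ outside $K$, and let $n'(v)$ count its coloured non-neighbours in $K$. The number of neighbours of $v$ in $K'$ is at most
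\[\Delta-e(v)-\bigl(3t_K-n(v)\bigr)-\bigl(s_1+2s_2-n'(v)\bigr).\]
Let a bar denote the average over $W$. All the quantities are integers, so it is enough to prove
\begin{equation}\label{eq:goal}
\bar e+t_K-\bar n-\bar n'-s_1-2s_0>-1.
\end{equation}

By~\ref{R2} we have $\bar n\le t_K$. The non-neighbours in $K^0$ of a vertex of $K^0$ form a clique, so $\bar n'\le4c(j_K+n_K)/\rho$. By~\ref{R4} and~\eqref{eq:s0}, the edges from $W$ to non-special vertices of other pieces contribute at least $\eps^2f_K/10\ge2s_0$ to $\bar e$. Let $\Gamma$ be the contribution to $\bar e$ of the edges to coloured vertices; these edges have not yet been counted. It remains to show that
\begin{equation}\label{eq:goal2}
\Gamma-s_1-4c(j_K+n_K)/\rho>-1.
\end{equation}

Suppose first that $|B_K|\le\eps^2e_K/4$. The edges from $W\cap X_K$ to $S$ give $\Gamma\ge\eps^2e_K/2$, and so $\Gamma-s_1\ge\eps^2e_K/4$. As $j_K+n_K\le501e_K$, inequality~\eqref{eq:goal2} follows.

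Otherwise, \eqref{eq:defer} and~\eqref{eq:heavy} give $j_K\le6000(n_K+1)/(\xi\eps^2)$. Each single colour contributes at least $1-\omega/|W|\ge1-2c/\rho$ to $\Gamma$. Each vertex deferred by $K$ contributes at least $0.3$ by~\ref{R1}, and its colour is not single. The left side of~\eqref{eq:goal2} is therefore at least
\[0.3n_K-6c(j_K+n_K)/\rho\ge0.3n_K-0.1(n_K+1)>-1.\]

This proves~\eqref{eq:goal}. Lemma~\ref{lem:complete} now gives a $q$-colouring of $G$, which proves Theorems~\ref{thm:main} and~\ref{thm:stab}. \qed

\section{Concluding remarks}

We have not proved Conjecture~\ref{conj:reed} in full. For large $\Delta$, Theorems~\ref{thm:reed} and~\ref{thm:main} leave the range $c\Delta<\omega<(1-10^{-8})\Delta$. Our treatment of the sparse part cannot cover all of it. A five-cycle with its vertices replaced by equal cliques has no $(\sigma,\Delta)$-dense set for small $\sigma$, yet it needs about $5\Delta/6$ colours. A potential suited to this range would have to take account of large cliques as well as degrees.

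Lemma~\ref{lem:rates} is proved by compactness, so we obtain no explicit value of $c$. It would be useful to have one, and to decide whether the colouring can be found in polynomial time, as it can in~\cite{DKPSalg}. Our treatment of the pieces relies on all vertices having the same colours available, and we leave open the list version of Theorem~\ref{thm:main}.

\appendix

\section{Proofs for the main framework}\label{app:framework}

This appendix proves Lemma~\ref{lem:rates}. Its notation is independent of Section~\ref{sec:app}.

\subsection{Reduction to a single move}

Given multipliers $y_v>0$, define
\[\nu(X)=\sum_{v\in X}y_vw_v,\qquad m=\frac{\mu+\nu}2,\qquad d(v,X)=\frac12\left(\mu(N(v)\cap X)+\frac{\nu(N(v)\cap X)}{y_v}\right).\]
Write $V$ for the vertex set and $d(v)=d(v,V)$. Consider the symmetric bilinear form
\[Q(f,f')=\sum_u\sum_{v\in N(u)}\frac{y_u+y_v}2\,w_uw_vf(u)f'(v),\qquad Q(f)=Q(f,f).\]
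It satisfies $Q(\one_X,\one_Y)=\int_Xd(v,Y)\,d\nu(v)$ and $Q(\one_X)\le\mu(X)\nu(X)\le m(X)^2$. Expanding the potential shows that the \emph{total gain} of a move $M=(J,h)$ is
\begin{equation}\label{eq:gain}
\sum_vy_vg_M(v)=\sum_{u\in J}\kappa(u)y_u-2\int h(v)\bigl(1-d(v)\bigr)\,d\nu(v)-Q(h).
\end{equation}

\begin{lemma}\label{lem:move}
For every $\sigma$ there is an integer $\ell$ such that the following holds. Assume the hypotheses of Lemma~\ref{lem:rates} with $\ell$ in place of $k$, and let $y>0$. Let $U_0\subset\dots\subset U_\ell$ satisfy $|d(v)-1|\le1/\ell$ for $v\notin U_0$, and $d(v,U_i)\le1/\ell$ for $v\notin U_{i+1}$. Let $z\notin U_\ell$ satisfy $\nu(N(z))\le1.001y_z$.

Then some $\ell$-move $(J,h)$ has total gain at least $y_z/\ell$, satisfies $\sum_{u\in J}y_u+\nu(\supp h)\le\ell y_z$, and has both $J$ and $\supp h\setminus N[J]$ disjoint from $U_0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:rates}]
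Consider finitely supported rates on $\ell$-moves such that, for each $v$,
\begin{equation}\label{eq:packing}
\sum_{M:\,v\in J_M}x_M\le w_v\qquad\text{and}\qquad\sum_{M:\,v\in\supp h_M\setminus N[J_M]}x_M\le1.
\end{equation}
The moves whose supports contain $v$ then have total rate at most $1+w_v+\mu(N(v))\le4$.

Let $\theta>0$ be small in terms of $\ell$. We show that, for every $y>0$, some such rates have total gain at least $\theta\nu(V)$. This suffices. Indeed, the vectors $\sum_Mx_Mg_M$ form a bounded convex set, so by hyperplane separation one of them exceeds $\theta w/2$ in every coordinate. We may then take $k=\max(\ell,2/\theta)$.

Suppose that the statement fails for some $y$. Using the moves $(\varnothing,\pm\one_v)$ at rate $1$ in~\eqref{eq:gain}, we find that $\int|1-d(v)|\,d\nu\le\theta\nu(V)$.

Now start from zero rates, and call a vertex \emph{saturated} if one of its constraints~\eqref{eq:packing} is an equality. We repeatedly take a move from Lemma~\ref{lem:move} and raise its rate until a new vertex is saturated. The $\nu$-measure of the saturated vertices is at most $\ell^2$ times the total gain so far, so it is at most $\ell^2\theta\nu(V)$.

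To find the next move, let $U_0$ consist of the saturated vertices and those with $|d(v)-1|>1/\ell$. Let $U_{i+1}=U_i\cup\{v:d(v,U_i)>1/\ell\}$. By the symmetry of $Q$,
\[\nu(U_{i+1})\le\nu(U_i)+\ell\int_{U_i}d(v)\,d\nu\le(1+\ell)\nu(U_i)+\ell\theta\nu(V).\]
Hence $\nu(U_\ell)\le10^{-4}\nu(V)$. The $\nu$-average of $\nu(N(z))/y_z$ equals that of $d(z)$, which is at most $1+\theta$. Markov's inequality therefore provides a suitable $z\notin U_\ell$. So the process never stops, which is impossible in a finite graph.
\end{proof}

\subsection{Passing to a limit}

Suppose that Lemma~\ref{lem:move} fails for some $\sigma$. Take a counterexample for each $\ell$, scaled so that $y_z=1$, and fix a non-principal ultrafilter on the indices $\ell$.

From now on a vertex, set or function means a sequence of these, one in each counterexample. Conditions that define sets are evaluated in each counterexample separately. Numerical quantities such as $\mu(X)$ and $Q(f)$ are limits along the ultrafilter. A finite partition is one with boundedly many parts.

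A set $X$ is \emph{null} if $m(X)=0$. It is \emph{tame} if it lies within bounded distance of $z$, has $m(X)<\infty$, and meets $U_i$ in a null set for every fixed $i$. It is \emph{moderate} if, in addition, it avoids $U_0$ and $y$ lies between two positive constants on it. A function is tame if it is bounded and has tame support. A vertex $u$ is tame if it lies within bounded distance of $z$, has $0<y_u<\infty$, and lies outside $U_i$ for every fixed $i$. We use three facts.
\begin{itemize}
\item If $u$ is tame, then so is $N[u]$.
\item A moderate set that is not null contains two non-adjacent tame vertices. Indeed, removing $U_i$ leaves positive weight if $i$ tends to infinity slowly enough, and cliques have weight $0$.
\item If $X$ is moderate and $\eps>0$, then $X'=\{x:\mu(N(x)\cap X)\ge\eps\}$ is tame. This follows from $\eps\,m(X'\cap B)\le\int_Xm(N(v)\cap B)\,d\mu(v)$, applied with $B=V$ and with $B=U_i$.
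\end{itemize}

Let $J$ be an independent set of at most two tame vertices, and let $h\le1$ be tame and equal to $1$ on $N[J]$. Then
\begin{equation}\label{eq:key}
Q(h)\ge\sum_{u\in J}\kappa(u)y_u.
\end{equation}
To see this, set $h=0$ on $U_0\setminus N[J]$, which changes $h$ only on a null set. The result meets every requirement of Lemma~\ref{lem:move} other than the bound on the gain. Its total gain is thus at most $0$ in the limit. The middle term of~\eqref{eq:gain} is non-negative in the limit, since $d=1$ outside $U_0$ and $\nu(N[J]\cap U_0)=0$. This proves~\eqref{eq:key}.

Taking $J=\varnothing$ and scaling shows that $Q$ is positive semidefinite on tame functions. Write $\|f\|=Q(f)^{1/2}$.

\begin{claim}\label{cl:cancel}
Let $X$ be moderate and let $C,\theta>0$. There is a finite partition of $X$ such that $\|f\|\le\theta$ whenever $f$ is supported on $X$, satisfies $|f|\le C$, and has $\mu$-integral zero on every part. The same holds for every finite refinement.
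\end{claim}

\begin{proof}
The weak regularity lemma of Frieze and Kannan~\cite{FrKa99} approximates a bounded kernel, to any given accuracy in cut norm, by a kernel that is constant on the products of boundedly many parts. Apply it to the kernel of $Q$ on $(X,\mu)$. The quadratic form of the approximating kernel vanishes at $f$.
\end{proof}

We use Claim~\ref{cl:cancel} as follows. Suppose that $N[J]$ misses a fixed positive fraction of a part $P$. Put $h=1$ on $P\cap N[J]$ and make $h$ constant on the rest of $P$. Then $h$ can be given any prescribed non-positive average on $P$, with a bound on $|h|$ that depends only on this fraction and this average. On null parts we simply put $h=1$.

\subsection{Finding an almost complete subgraph}

\begin{claim}\label{cl:block}
Let $T_0\subset X_0$ be moderate sets with $\mu(T_0)>0$, and let $\eps>0$. There is a moderate set $X$ such that, for every small $\theta>0$, there are a set $T\subset T_0$ with $\mu(T)>0$, a tame vertex $u\in T$, and a set $B\subset X$ with the following properties.
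\begin{enumerate}[label=\upshape(\roman*)]
\item $|y_x/y_u-1|\le\theta$ for all $x\in T\cup B$, and $\mu(B\setminus N(v))\le\theta\mu(B)$ for all $v\in T$.
\item $\mu(B)^2+\bigl(1-d(u,X_0\cup B)\bigr)^2\ge1/2-\eps$.
\item If $\mu(B)>0$, then $B$ has density $1-O(\theta)$, and $\|\one_B/\mu(B)-\one_T/\mu(T)\|^2=O(\theta)y_u$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $L$ be a large integer, and let $V_L=\{x\notin U_0:1/L\le y_x\le L\}$. For tame $u\in T_0$, the bound $Q(\one_Z)\le\mu(Z)\nu(Z)$ gives $\|\one_{N[u]\setminus V_L}\|=O(L^{-1/2})$. Define moderate sets
\[X_{i+1}=X_i\cup\{x\in V_L:\mu(N(x)\cap X_i)\ge L^{-2}\}.\]
Every $u\in T_0$ has an index $i<L^2$ with $\mu(N(u)\cap X_{i+1}\setminus X_i)\le2L^{-2}$. Shrink $T_0$ so that this index is constant, keeping $\mu(T_0)>0$, and let $X=X_i$. The set $R_u=N(u)\cap V_L\setminus X$ then satisfies
\[Q(\one_X,\one_{R_u})\le6/L\qquad\text{and}\qquad Q(\one_{R_u})\le y_u\bigl(1-d(u,X)\bigr)^2.\]

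Let $\theta'$ be much smaller than $\theta$ and $\eps$. Partition $X$ by Claim~\ref{cl:cancel} with parameters $1/\theta'$ and $\theta'$. Refine so that $y$ varies by a factor of at most $1+\theta'$ on each part. For $v\in T_0$, let $B_v$ be the union of the non-null parts $P$ with $\mu(P\setminus N(v))\le\theta'\mu(P)$. Choose a non-null set $T\subset T_0$ inside one part on which $B_v$ is a constant set $B$, and choose a tame $u\in T$.

For a part $P\subset B$ and $x\in P$, the Cauchy--Schwarz inequality for $\one_T$ and $\one_P$ gives
\[(y_u+y_x)/2\le(1+O(\theta'))\sqrt{y_uy_x}.\]
Hence $y_x/y_u=1+O(\sqrt{\theta'})$, which proves~(i). By~(i), the functions $\one_B/\mu(B)$ and $\one_T/\mu(T)$ have inner product at least $(1-O(\theta))y_u$ and squared norms at most $(1+O(\theta))y_u$. This gives~(iii).

Finally, define $h$ to be $1$ on $N[u]\cup B$, to have average zero on the other non-null parts, and to vanish outside $X\cup N[u]$. Then $\|h-\one_B-\one_{R_u}\|\le\theta'+O(L^{-1/2})$. So~\eqref{eq:key} with $J=\{u\}$ gives~(ii).
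\end{proof}

By~\eqref{eq:key} we have $Q(\one_{N[z]})\ge1/2$. For large $L$, the set $X_0=N(z)\cap V_L$ therefore satisfies $\int_{X_0}d(u,X_0)\,d\nu\ge0.4999$. Since $\nu(X_0)\le1.001$, the set $T_0=\{u\in X_0:d(u,X_0)\ge0.499\}$ is not null.

Claim~\ref{cl:block} now gives sets $B$ of weight at least $0.495$, all inside one moderate set. Let $\theta$ tend to $0$ slowly along the ultrafilter. We obtain a moderate set $F$ of weight at least $0.49$ and density $1$, on which $y$ converges uniformly to a positive constant. Inequality~\eqref{eq:key} is homogeneous in $y$, so we may rescale to make this constant $1$. Put
\[e=\one_F/\mu(F),\qquad p(x)=\mu(N(x)\cap F)/\mu(F),\qquad E_\gamma=\{x:p(x)\ge\gamma\}.\]
Then $\|e\|=1$, and $Q(e,f)=\int fp\,dm$ for tame $f$.

Every non-null $T\subset F$ satisfies $\|\one_T/\mu(T)-e\|=0$. Taking inner products with $\one_P$ and with $2\one_P/(1+y)$ gives the following. For every moderate $P$ and every $\theta>0$, all $u\in F$ outside a null set satisfy
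\begin{equation}\label{eq:typical}
\Bigl|m(N(u)\cap P)-\int_Pp\,dm\Bigr|\le\theta\qquad\text{and}\qquad\Bigl|\mu(N(u)\cap P)-\int_Pp\,d\mu\Bigr|\le\theta.
\end{equation}

For $\gamma>0$ and $P\subset E_\gamma$ we have $\gamma m(P)\le Q(e,\one_P)\le\|\one_P\|\le\sqrt{\mu(P)\nu(P)}$. Apply this to the parts of $E_\gamma$ where $y$ is large or small. It shows that $E_\gamma$ is moderate apart from a null set. It also shows that $y=1+O(\sqrt\gamma)$ on $E_{1-\gamma}$ apart from a null set, and that $E_{1-\gamma}$ has density $1-O(\sqrt\gamma)$.

Let $\gamma$ tend to $0$ slowly. We obtain a moderate set $F^+\supset F$ of density $1$ and weight $\inf_\gamma\mu(E_{1-\gamma})$, on which $y$ tends to $1$. Replacing $F$ by $F^+$ changes $e$ by a function of norm zero, so it preserves all integrals of $p$ over tame sets. In particular, the new $E_{1-\gamma}$ lies in the old $E_{1-2\gamma}$ apart from a null set. After this replacement,
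\begin{equation}\label{eq:maximal}
m(E_{1-\gamma}\setminus F)\to0\quad\text{as }\gamma\to0.
\end{equation}

Write $a=\mu(F)\ge0.49$ and $b=1-a$. Since $d=1$ on $F$, we have $b\ge0$, and $Q(e,\one_P)\le b$ for every tame $P$ disjoint from $F$.

Suppose that $b=0$. The set $F\setminus A$ is not $\sigma$-dense, so $\mu(F\cap A)>0$. Choose non-adjacent tame $u,u'\in F\cap A$ that satisfy~\eqref{eq:typical} for $P=F$. Then~\eqref{eq:key} gives
\[1+2\sigma\le\|\one_{F\cup N[u]\cup N[u']}\|^2\le(1+2\theta)^2,\]
which is false for small $\theta$. Hence $b>0$.

\subsection{Finishing the proof of Lemma~\ref{lem:move}}

Let $\eps>0$ be small in terms of $b$; implicit constants now depend only on $b$. By~\eqref{eq:maximal}, choose $\gamma\in(0,\eps)$ with $m(E_{1-\gamma}\setminus F)\le\eps$. Let $X$ be $E_\eps\setminus(E_{1-\gamma}\cup F)$, with a null set removed to make it moderate. Put
\[Y=\{x\in X:p(x)\ge1/2-\eps\},\qquad\beta=Q(e,\one_Y),\qquad\lambda=\|\one_Y\|,\qquad r=b-\beta\ge0.\]
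Then
\begin{equation}\label{eq:Y}
(1/2-\eps)\,m(Y)\le\beta\le\lambda\le m(Y).
\end{equation}
Let $t=a\beta/\lambda^2$, or $t=0$ if $Y$ is null. Partition $X$ by Claim~\ref{cl:cancel} with parameters $4(1+t)/\gamma$ and $\eps$, in such a way that $Y$ is a union of parts.

For $u\in F$, let $R_u=N(u)\setminus(F\cup E_\eps)$. The average of $Q(\one_Y,\one_{R_u})$ over $u\in F$ is at most $\eps\nu(Y)=O(\eps)$. So we can choose non-adjacent tame $u,u'\in F$ for which this quantity is $O(\eps)$, and which satisfy~\eqref{eq:typical}, with a sufficiently small $\theta$, for $F$ and for every part.

Write $R=R_u$ and $R'=R_{u'}\setminus R_u$. Each of these sets has $m$-measure at most $r+O(\eps)$, and its indicator has inner product $O(\eps)$ with both $e$ and $\one_Y$. Moreover, $N[u]$ misses at least a $\gamma/2$ fraction of each non-null part, and $N[u]\cup N[u']$ misses at least an $\eps$ fraction of each non-null part outside $Y$.

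We apply~\eqref{eq:key} in two ways, each time with $h=1$ on $(F\cup E_\eps)\setminus X$. For $J=\{u\}$, let $h$ have average $-t$ on the parts in $Y$ and $0$ on the other parts, and let $h=-s$ on $R'$. For $J=\{u,u'\}$, let $h=1$ on $Y$, with average $0$ on the other parts. This gives
\begin{align}
\|ae-t\one_Y+\one_R-s\one_{R'}\|^2&\ge1/2-O(\eps)\qquad\text{for }s\in\{0,1/2\},\label{eq:single}\\
\|ae+\one_Y+\one_R+\one_{R'}\|^2&\ge1-O(\eps).\label{eq:pair}
\end{align}
If $Y$ is not null, then expanding~\eqref{eq:single} with $s=0$, and using $Q(\one_Y,\one_R)\ge0$, gives
\begin{equation}\label{eq:I}
a^2(1-\beta^2/\lambda^2)+r^2\ge1/2-O(\eps).
\end{equation}
Expanding~\eqref{eq:pair}, and using $1-a^2-2a\beta=2ar+b^2$, gives
\begin{equation}\label{eq:II}
\lambda^2+4r^2\ge2ar+b^2-O(\eps).
\end{equation}

\subsubsection{The case $a\le3/4$}

If $Y$ is not null, then~\eqref{eq:Y} and~\eqref{eq:I} give $\frac34a^2+b^2\ge1/2-O(\eps)$. But the left side is less than $0.49$ for $a\in[0.49,0.75]$. So $Y$ is null.

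Put $x=Q(\one_R,\one_{R'})$. Then~\eqref{eq:pair}, and~\eqref{eq:single} with $s=1/2$, yield
\[a^2+2b^2+2x\ge1-O(\eps)\qquad\text{and}\qquad a^2+\tfrac54b^2-x\ge\tfrac12-O(\eps).\]
Hence $3a^2+\frac92b^2\ge2-O(\eps)$. The left side is less than $1.97$ for $a\in[0.49,0.75]$, a contradiction.

\subsubsection{The case $a>3/4$}

Here $a>3b$. The function $4(b-r)^2+4r^2-2ar-b^2$ is convex in $r$, and is at most $-2b^2$ at $r=b/2$ and at $r=b$. Since $\lambda\le2\beta+O(\eps)$, inequality~\eqref{eq:II} forces $r<b/2<\beta$. In particular $Y$ is not null.

As $1-a^2-2r^2\ge b$, inequality~\eqref{eq:I} gives
\begin{equation}\label{eq:lambda}
\lambda^2\ge2\beta^2.
\end{equation}
Thus $\mu(Y)\nu(Y)\ge2\beta^2$, while $\mu(Y)+\nu(Y)\le4\beta+O(\eps)$ by~\eqref{eq:Y}. It follows that
\begin{equation}\label{eq:nuY}
\nu(Y)\le(2+\sqrt2)\beta+O(\eps).
\end{equation}
We next use moves that select a vertex of $Y$.

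\begin{claim}\label{cl:Y}
All $x\in Y$ outside a null set satisfy $d(x,F)+0.58\,d(x,Y)\le1-1/\sqrt2+\eps$.
\end{claim}

\begin{proof}
Suppose not. Apply Claim~\ref{cl:block} with $X_0=F\cup Y$ and with $T_0$ the set of exceptions, obtaining $T$, a vertex $x\in T$, and $B$. The error parameters of that claim can be arbitrarily small compared with everything fixed so far, and we suppress the resulting errors.

By~\eqref{eq:typical}, almost every vertex of $F$ is adjacent to at most a $1-\gamma/2$ fraction of $T$. Since $T$ is almost completely joined to $B$, the weight of $B\cap F$ is negligible. Writing $\alpha=\mu(B)$, we obtain from part~(ii) of the claim that
\[\alpha^2+\bigl(1-d(x,F)-\max(\alpha,d(x,Y))\bigr)^2\ge1/2,\]
where the expression in the large parentheses is non-negative.

If $\alpha\le1/2$, then $\sqrt{1/2-\alpha^2}\ge1/\sqrt2-0.42\alpha$ by concavity. Hence $d(x,F)+0.58\,d(x,Y)\le1-1/\sqrt2$, contrary to $x\in T_0$.

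If $\alpha>1/2$, we still have $d(x,F)\le1-1/\sqrt2$. Since $d(x,F)=ap(x)(1+1/y_x)/2$, with $a>3/4$ and $p(x)\ge1/2-\eps$, this implies $y_x\ge1.7$. Part~(iii) of the claim now gives
\[Q(e,\one_B)\ge\alpha\,(1/2-\eps)(1+y_x)/2>0.3.\]
This contradicts $Q(e,\one_{B\setminus F})\le b<1/4$.
\end{proof}

Integrate Claim~\ref{cl:Y} over $Y$ with respect to $\nu$. By~\eqref{eq:nuY} and the identity $(1-1/\sqrt2)(2+\sqrt2)=1$, we get $a\beta+0.58\lambda^2\le\beta+O(\eps)$. Therefore $\lambda^2\le1.73b\beta$. Together with~\eqref{eq:lambda}, this gives $r\ge0.13b$.

Substituting $\lambda^2\le1.73b(b-r)$ and $a>3b$ into~\eqref{eq:II}, we find that
\[0.73b^2-7.73br+4r^2\ge-O(\eps).\]
The left side is at most $-0.2b^2$ for $r\in[0.13b,b/2]$. This contradiction proves Lemma~\ref{lem:move}. \qed

\section{Proofs for the application}\label{app:app}

\subsection{Proof of Lemma~\ref{lem:matching}}

This is the standard argument for graphs of independence number two; see~\cite{Kin09}. Let $H$ have $n$ vertices, and suppose that a maximum matching of its complement misses $s$ of them. Then $\chi(H)=(n+s)/2$. By the Tutte--Berge formula, there is a set $Z$ whose removal from the complement leaves $s+|Z|$ odd components. One vertex from each of these forms a clique of $H$, so $|Z|\le\omega$.

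Let $v\notin Z$. It has at least $n-1-\deg_H(v)-|Z|$ non-neighbours outside $Z$. They lie in its component and form a clique of $H$. Adding one vertex from every other odd component gives $\omega\ge n+s-2-\deg_H(v)$. Hence $\chi(H)\le\lfloor(\deg_H(v)+\omega+2)/2\rfloor$, as required. \qed

\subsection{Proof of Lemma~\ref{lem:complete}}

We adapt a switching argument of Aharoni, Berger and Ziv~\cite{ABZ07}. Assign to each piece exactly as many usable colours as it has cells. Process the colours one at a time. When we process $a$, each piece to which it was assigned will gain one coloured cell, by one of the following options.

If the piece has at least $\Delta/8$ uncoloured cells, an option gives colour $a$ to one of them that has no neighbour of colour $a$. Otherwise it has at least $\Delta/8$ coloured cells, and we fix an uncoloured cell $C$. An option then takes a coloured cell $C'$, transfers its colour to $C$, and gives colour $a$ to $C'$. We require that $C'$ has no neighbour of colour $a$, and that no neighbour of $C$ outside the piece has the colour of $C'$.

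A cell has at most $6\eps\Delta$ neighbours outside its piece. So each piece has at least $\Delta/8-\Delta/100-6\eps\Delta\ge\Delta/10$ options. Options in different pieces conflict only if the cells receiving $a$ are adjacent, or if the two fixed cells are adjacent and receive the same colour. Each option thus conflicts with at most $12\eps\Delta$ others. Theorem~\ref{thm:haxell} provides compatible options for all the pieces. \qed

\subsection{Proof of Lemma~\ref{lem:special}}

We use the theorem of Beck and Fiala~\cite{BeFi81} in the following form. Given non-negative functions $f_i$ on a finite set $Z$ with $\sum_if_i(x)\le D$ for all $x$, there is $Z'\subset Z$ such that
\[\Bigl|\sum_{x\in Z'}f_i(x)-\rho\sum_{x\in Z}f_i(x)\Bigr|\le2D\qquad\text{for all }i.\]

First split the tight pieces into four classes, so that at least half of the edges designated for each piece end outside its class. As in~\cite{KOSZW17}, order the pieces and give each two bits. Choose the first bits in increasing order, so that at least half of a piece's designated edges to earlier pieces see a different bit. Choose the second bits likewise in decreasing order.

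Treat the classes in turn. For each, apply the Beck--Fiala theorem to the union of its sets $K^*$, and declare the selected vertices special. We use the following functions of a vertex $x$.
\begin{itemize}
\item For each $K$ in the class, the indicators of the sets $K^*\cap X$ in~\ref{R1}, and the function $n(x)/(3t_K)$ on $K^*$ if $t_K>0$.
\item For each tight $K$ not containing $x$, the number of edges from $K^*\setminus Y_K$ to $x$, and the number of edges designated for $K$ that end at $x$.
\item For the piece $K$ containing $x$, the number of edges designated for $K$ at $x$ that end outside the class, at a vertex that is not yet special.
\item For each $K$ in an earlier class, the number of edges designated for $K$ that join $R_K$ to $x$.
\end{itemize}
These functions sum to $O(\eta\Delta)=o(\Delta)$ at each vertex. Property~\ref{R1} follows at once. So does~\ref{R2}, because $\sum_{v\in K^0}n(v)\le6\eps t_K\Delta$.

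Properties~\ref{R3} and~\ref{R4} are trivial if $f_K=0$, so let $f_K\ge1$. At most $f_K|K|$ edges join $K^*\setminus Y_K$ to other pieces, which gives~\ref{R3}. Let $E\ge\eps^2f_K\Delta$ be the number of edges designated for $K$. When the class of $K$ is reached, at least $0.49E$ of them end outside the class at non-special vertices. At least $0.48\rho E$ of those start in $R_K$. The later classes then make the other end special for at most $2\rho^2E+o(\Delta)$ of them. This gives~\ref{R4}. \qed

\subsection{Proof of Lemma~\ref{lem:samples}}

Choose all terms of all samples independently and uniformly. We have a bad event for each vertex and palette in~\ref{S1}, for each vertex in~\ref{S2}, and for each piece in~\ref{S3} and~\ref{S4}. Each event depends only on the samples of pieces that contain or are adjacent to the vertex or piece in question. It is therefore independent of all but at most $\Delta^5$ other events. By the local lemma, it suffices to bound each probability by $\Delta^{-10}$.

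\emph{Property~\ref{S1}.} The fraction of pairs in $M_K$ that contain a neighbour of $u$ is at most $\pi_K=3|N(u)\cap K|/(\rho\Delta)$, and $\sum_K\pi_K\le3\beta_u/\rho$. So $u$ touches at most $3g\beta_u/\rho$ of the $a$-samples in expectation.

The fraction $\pi$ of pairs in $M_K$ that are not free of $u$ is at most $\min(\pi_K,1-\eps/4)$. Hence fewer than $200$ terms are free of $u$ with probability at most $g^{200}\pi^{g-200}\le\pi_K/g$. With Markov's inequality, this gives
\[\EE\cost(u,a)\le\frac{18\beta_u}{\rho g}+(2g\eta+\sigma)\frac{3g\beta_u}{\rho}\le\beta_u.\]
The costs lie in $[0,3]$ and are independent for different colours, so the Chernoff bound applies.

\emph{Property~\ref{S2}.} For each colour, $v$ touches a sample of another piece with probability at most $3g\eta/\rho=o(1)$. Again the Chernoff bound applies.

\emph{Property~\ref{S3}.} If $f_K=0$ then no term is void, so let $f_K\ge1$. Below, $C$ denotes constants that depend only on $g$ and $\rho$. Fix a colour $a$. Let $Z$ be the number of edges from the pairs of $M_K$ to the terms of the $a$-samples of other pieces $K'$ with $f_{K'}\le f_K$, counted with multiplicity.

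Every vertex involved has at most $f_K$ neighbours in other pieces. So $Z$ is a sum of independent variables in $[0,2f_K]$, with mean at most $Cf_K$. Hence $\EE Z^{100}\le(Cf_K)^{100}$, and $a$ is spoilt with probability at most
\[g^{100}\,\EE(Z/|M_K|)^{100}\le(Cf_K/\Delta)^{100}.\]
Different colours are independent. With $i=\lfloor\rho f_K\rfloor+1$, the probability that at least $i$ colours are spoilt is at most
\[\binom qi(Cf_K/\Delta)^{100i}\le(Cf_K/\Delta)^{99i}.\]
This is at most $\Delta^{-49}$ if $f_K\le\sqrt\Delta$. Otherwise it is at most $2^{-\rho\sqrt\Delta}$, because $f_K\le\eta\Delta$.

\emph{Property~\ref{S4}.} The property cannot fail for $s\le1$. A union bound over the $s$ samples, the $s-1$ pairs and the chosen terms bounds the failure probability by
\[\sum_{2\le s\le\eta\Delta}\binom qs\binom{|M_K|}{s-1}\left(2^g\Bigl(\frac s{|M_K|}\Bigr)^{100}\right)^s\le\sum_{2\le s\le\eta\Delta}\bigl(C(s/\Delta)^{98}\bigr)^s\le\Delta^{-10}.\]
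This completes the proof. \qed

\end{document}
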